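\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[itemize]{label=$\circ$}

\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\codim}{\mathrm{codim}}
\newcommand{\ds}{\mathrm{ds}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Cov}{\mathsf{Covered}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
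\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}

\begin{document}

\title{Testing Decision Trees Requires\\ Almost Polynomially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the first superpolylogarithmic lower bound on the query complexity of testing decision trees. For adaptive testers with two-sided error, under the uniform distribution:
\begin{itemize}
\item Testing size-$s$ decision trees takes $s^{\Omega(1/\log\log s)}$ queries, for every constant distance $\eps<\frac12$ and already over $n=\lceil 2\log s\rceil$ variables.
\item A tester whose cost is polynomial in $1/\eps$ must pay a factor of $s^{\Omega(1)}$.
\item Telling size-$s$ trees from functions that are $(\frac12-\frac1K)$-far from all size-$Ks$ trees takes $2^{\Omega(L/\log L)}$ queries, where $L=\log s/\log K$.
\end{itemize}
The best known bounds were $\tilde\Omega(\log s)$ and $\tilde O(s)$. Our results close this exponential gap up to a $\log\log s$ factor in the exponent. They also show that the polylogarithmic-query tester and reconstructor of Blanc, Lange, and Tan cannot be made size-preserving.

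The proof turns a public-coin interactive proof into a function whose optimal decision trees are the winning provers, and applies this to the sumcheck protocol.
\end{abstract}

\section{Introduction}

We study the problem of {\sl testing} decision trees: given queries to $f:\zo^n\to\zo$, decide whether $f$ is computed by a decision tree with $s$ leaves or is far from every such tree. A tester tells us whether a small tree exists before we pay to learn one. Learning takes $\Omega(s)$ queries, and the basic question is whether testing can be exponentially cheaper.

For juntas it can: $k$-juntas are testable with $\tilde O(k)$ queries~\cite{Bla09}, although they take $\Omega(2^k)$ queries to learn. For decision trees the question has been open since the work of Diakonikolas et al.~\cite{DLM07}, with the known bounds standing at $\tilde\Omega(\log s)$ and $\tilde O(s)$. Blanc, Lange, and Tan~\cite{BLT20} showed that $\polylog(s)\cdot\log n$ queries suffice for a relaxed task, in which the tester need only reject functions that are far from trees of size $s^{O((\log s)^2)}$. They asked how much of this blowup in size can be removed, and whether the exponential gap for the unrelaxed task can be closed.

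\subsection{Our contributions}

We show that testing decision trees is not exponentially cheaper than learning them.

\begin{theorem}[Main result]\label{thm:main}
Fix $\eps\in(0,\frac12)$. Let $s$ be sufficiently large and $n\ge 2\log s$. Consider a randomized algorithm which, given queries to $f:\zo^n\to\zo$,
\begin{itemize}
\item Accepts with probability at least $2/3$ if $f$ is a size-$s$ decision tree;
\item Rejects with probability at least $2/3$ if $f$ is $\eps$-far from every size-$s$ decision tree.
\end{itemize}
Then the algorithm makes $s^{\Omega(1/\log\log s)}$ queries.
\end{theorem}

The bound is unconditional and allows adaptive queries and unlimited computation. It applies in particular to tolerant testers, and to algorithms that estimate the distance from $f$ to the nearest size-$s$ tree.

\subsubsection{Implications and further results}

The known testers have a polynomial dependence on $1/\eps$. For such testers we remove the $\log\log s$.

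\begin{theorem}[A polynomial lower bound]\label{thm:poly}
Let $A\ge1$. Suppose that size-$s$ decision trees can be tested, for all $n$, $s$ and $\eps$, with $Q(s)\cdot(n/\eps)^A$ queries. Then $Q(s)\ge s^{\Omega(1/\log(2A))}$ whenever $s$ is a sufficiently large power of two.
\end{theorem}

Together with the $\tilde O(s/\eps)$ upper bound of~\cite{Bsh20}, this shows that the optimal dependence on $s$ for these testers is $s^{\Theta(1)}$.

\paragraph{Relaxed testing and reconstruction.} Theorem~\ref{thm:main} is a special case of a tradeoff between the number of queries and the blowup in size.

\begin{theorem}[Queries versus blowup]\label{thm:gap}
Let $K\ge2$ and $n\ge2\log s$, and suppose that $L=\log s/\log K$ exceeds a sufficiently large absolute constant. Distinguishing size-$s$ decision trees from functions that are $(\frac12-\frac1K)$-far from every size-$Ks$ decision tree requires $2^{\Omega(L/\log L)}$ queries.
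\end{theorem}

For example, with $K=2^{(\log s)^{0.99}}$ the task still takes $2^{(\log s)^{\Omega(1)}}$ queries, even though the functions to be rejected have almost no correlation with any tree of size $Ks$. The same tradeoff governs reconstruction, the main problem of~\cite{BLT20}.

\begin{corollary}[Reconstruction]\label{cor:reconstruct}
Let $s,n,K,L$ be as in Theorem~\ref{thm:gap}, with $K\ge4$. Consider an algorithm which, for every $f:\zo^n\to\zo$ and every setting of its random bits, provides query access to a fixed decision tree $T$, where
\begin{itemize}
\item $T$ has size at most $Ks$;
\item If $f$ is a size-$s$ decision tree, then $\dist(f,T)\le 0.1$ with probability at least $0.9$;
\item Each query to $T$ is answered with at most $q$ queries to $f$.
\end{itemize}
Then $q\ge2^{\Omega(L/\log L)}$. In particular, $q\le\polylog(s)$ forces $K\ge s^{\Omega(1/(\log\log s\,\cdot\,\log\log\log s))}$.
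\end{corollary}

\paragraph{Depth and quantum testers.} Our hard instances also give the following.

\begin{corollary}\label{cor:depth}
For every fixed $\eps<\frac12$ and $n\ge2d$, testing depth-$d$ decision trees requires $2^{\Omega(d/\log d)}$ queries. This bound and those of Theorems~\ref{thm:main}--\ref{thm:gap} hold for quantum algorithms as well.
\end{corollary}

\subsection{Background and comparison with prior work}

\paragraph{Testing decision trees.} Kearns and Ron~\cite{KR00} studied a relaxed version of the problem in constant dimension. Diakonikolas et al.~\cite{DLM07} gave the first tester with $\poly(s/\eps)$ queries. This was improved to $\tilde O(s/\eps^2)$ by Chakraborty, Garc\'{\i}a-Soriano, and Matsliah~\cite{CGM11}, and to $\tilde O(s/\eps)$ by Bshouty~\cite{Bsh20}. The relaxed testers of~\cite{BLT20} and of Bshouty and Haddad-Zaknoon~\cite{BH21} allow a quasipolynomial blowup in size.

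For two-sided error, the lower bound recorded in~\cite{BLT20} is $\Omega(\log s)$~\cite{DLM07,BBM12}. Sa\u{g}lam's $\Omega(k\log k)$ bound for testing $k$-linearity~\cite{Sag18} is cited in~\cite{Bsh20} as showing that $\tilde O(s)$ is nearly optimal. However, a parity of $k$ variables has decision tree size $2^k$, so those instances give at most $O(\log s\log\log s)$. An $\Omega(s)$ bound is known for one-sided error~\cite{BBM12}. The lower bounds of Koch, Strassle, and Tan~\cite{KST23} are of a different kind: they concern running time, are conditional, and are for the distribution-free model.

\paragraph{Sources of our techniques.} Our starting point is a variant of the sumcheck protocol~\cite{LFKN92}. The fact that the sum of a multiquadratic polynomial is hidden from subexponentially many evaluations is due to Juma, Kabanets, Rackoff, and Shpilka~\cite{JKRS09} and Aaronson and Wigderson~\cite{AW09}. Our four-bit gadget is, up to symmetries, Ambainis's function~\cite{Amb06}. For amplification we use the discounted score of Ben-David and Blais~\cite{BB25}; see also~\cite{Dru12}. We reprove what we need from these works.

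Loff and Milovanov~\cite{LM25} encoded quantified boolean formulas into exact, worst-case decision tree depth to prove PSPACE-hardness. A public-coin protocol with an affine final test also underlies a recent PSPACE-hardness result for a different problem~\cite{CD26}. Our main new ingredient is Lemma~\ref{lem:structural}, which encodes a public-coin protocol in a way that is sound against trees that err on a constant fraction of uniform inputs, and that increases the length of the protocol by only a constant factor.

\subsection{Future directions}

\begin{itemize}
\item {\sl The last $\log\log s$:} We do not know whether testing at constant $\eps$ requires $s^{\Omega(1)}$ queries. The loss in Theorem~\ref{thm:main} arises because sumcheck with constant soundness needs a field larger than its number of rounds.
\item {\sl Polynomial blowup:} Corollary~\ref{cor:reconstruct} does not rule out a reconstructor that makes $\polylog(s)\cdot\log n$ queries and provides a tree of size $\poly(s)$. Is there one?
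\item {\sl Monotone functions:} Our instances rely heavily on parities. Is testing easier when $f$ is monotone?
\end{itemize}

\paragraph{Notation.} Logarithms are base $2$, and probabilities are uniform unless we say otherwise. We write $\dist(f,g)=\Pr_x[f(x)\ne g(x)]$, and call $f$ and $g$ $\eps$-far if $\dist(f,g)>\eps$. A {\sl coloring} is a function from a hypercube to a finite set of colors, and a decision tree for a coloring has colors at its leaves.

No tree queries a variable twice on one path. The size of a tree $T$ is its number of leaves, and $\cost_T(x)$ is the number of queries it makes on $x$. Thus $\E_x[2^{\cost_T(x)}]$ equals the size of $T$. We identify a node with the subcube of inputs that reach it, and write $\codim(C)$ for the number of variables fixed by a subcube $C$.

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:poly} and~\ref{thm:gap}}

All of our results follow from one pair of distributions.

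\begin{theorem}[Hard distributions]\label{thm:hard}
Let $R,m\ge1$, $b\ge2$, $d\ge400\,mbR$ and $n\ge2d$ be integers, and let $\delta=(1-2^{1-b})^R$. There are distributions $\Dyes$ and $\Dno$ over functions $f:\zo^n\to\zo$ such that:
\begin{enumerate}[label=(\alph*)]
\item Every $f$ in the support of $\Dyes$ is a depth-$d$ decision tree.
\item For every $f$ in the support of $\Dno$ and every decision tree $T$ of size $S$,
\[ 1-2\,\dist(f,T)\le \exp(-2^{-27}\delta m)\cdot(S/2^d)^{1/101}. \]
\item On any set of fewer than $2^R$ inputs, the values of $f$ have the same joint distribution under $\Dyes$ and $\Dno$.
\end{enumerate}
\end{theorem}

The idea is that a tester can see which small subcubes around a point are monochromatic, but cannot see whether they fit together into a tree. A tree must choose each query before it knows the later answers, just as a prover must send each message before it knows the later coins. The proof has three components:
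\begin{itemize}
\item An algebraic component (Section~\ref{sec:algebraic}) gives short interactive games whose value is hidden from any algorithm that inspects fewer than $2^R$ coin sequences.
\item A structural component (Section~\ref{sec:structural}) turns a game into a coloring, so that any good tree for the coloring must win the game.
\item An amplification step (Section~\ref{sec:amplify}) increases the gap and makes the function boolean.
\end{itemize}

\subsection{Algebraic component}\label{sec:algebraic}

\begin{definition}[Clause game]
A {\sl clause game} $\cG$ with $k$ rounds and $h$ clauses assigns to each $r\in\zo^k$ a list $\cG(r)$ of $h$ clauses over variables $\sigma_1,\dots,\sigma_k$. Each clause is a disjunction of exactly three literals of the form ``$\sigma_j=a$'', where $a\in\zo$. No variable occurs twice in the list, so $3h\le k$.

In round $j$ the prover sends a bit $\sigma_j$, which may depend on $r_1,\dots,r_{j-1}$, and then a uniform coin $r_j$ is revealed. The prover wins if $\sigma$ satisfies every clause of $\cG(r)$. The {\sl value} $\val(\cG)$ is the largest winning probability of any strategy.
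\end{definition}

Let $\F$ be the field with $2^b$ elements, identified with $\zo^b$ through a basis over $\F_2$. Let $\cP$ be the space of polynomials in $\F[X_1,\dots,X_R]$ of degree at most $2$ in each variable. For $P\in\cP$, let $\Phi(P)$ be the sum of the coefficients of those monomials in which every exponent is even. Let $\cP_0$ and $\cP_1$ consist of the polynomials with $\Phi(P)=0$ and $\Phi(P)=1$ respectively.

\begin{proposition}[cf.~\cite{JKRS09,AW09}]\label{prop:hide}
Let $Z\subseteq\F^R$ with $|Z|<2^R$. The restriction $P|_Z$ has the same distribution for uniform $P\in\cP_0$ as for uniform $P\in\cP_1$.
\end{proposition}

\begin{proof}
The multilinear polynomials form a space of dimension $2^R$, so some nonzero multilinear $W$ vanishes on $Z$. Write $X^I=\prod_{i\in I}X_i$, and scale $W$ so that some monomial $X^I$ has coefficient $1$. All exponents of $X^IX^J$ are even if and only if $J=I$, so $\Phi(X^IW)=1$. Hence $P\mapsto P+X^IW$ is a bijection from $\cP_0$ to $\cP_1$ that preserves $P|_Z$.
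\end{proof}

\begin{proposition}\label{prop:decompose}
For every $P\in\cP$ there are polynomials $U_i,V_i\in\F[X_1,\dots,X_{i-1}]$ such that
\[ P=\Phi(P)+\sum_{i=1}^R\big(U_iX_i+V_i\,(X_i^2+1)\big). \]
\end{proposition}

\begin{proof}
Write $P=P'+U_RX_R+V_RX_R^2$, where $P',U_R,V_R$ do not involve $X_R$. In characteristic two, $P=(P'+V_R)+U_RX_R+V_R(X_R^2+1)$. Since $\Phi(P'+V_R)=\Phi(P)$, we may induct on $R$.
\end{proof}

\begin{lemma}[Games from polynomials]\label{lem:game}
Let $k=5bR+b+3$ and $h=bR$. For each $P\in\cP$ there is a clause game $\cG_P$ with $k$ rounds and $h$ clauses such that:
\begin{enumerate}[label=(\alph*)]
\item If $P\in\cP_0$, then $\val(\cG_P)=1$.
\item If $P\in\cP_1$, then $\val(\cG_P)\le1-\delta/16$, where $\delta=(1-2^{1-b})^R$.
\item The list $\cG_P(r)$ depends on $P$ only through its value at one point $\rho\in\F^R$, and this point is determined by $r$ alone.
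\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=2bR$ and consider the following protocol, in which all coins are uniform.
\begin{enumerate}
\item For $i=1,\dots,R$: the prover sends $\alpha_i,\beta_i\in\F$, and then $\rho_i\in\F$ is revealed.
\item A vector $v\in\zo^b$ is revealed.
\item The prover sends bits $\pi_1,\dots,\pi_M$. We write $\pi_0$ for $\pi_M$.
\item Three bits $e,g,g'$ are revealed.
\end{enumerate}
Let $\mu_1,\dots,\mu_M$ be the bits sent in Step 1. There are coefficients $\lambda_j\in\F_2$, determined by $\rho$ and $v$, for which
\[ \Big\langle v,\ \sum_{i=1}^R\big(\alpha_i\rho_i+\beta_i(\rho_i^2+1)\big)\Big\rangle=\sum_{j=1}^M\lambda_j\mu_j \]
holds identically in the prover's bits. Set $\nu_1=\langle v,P(\rho)\rangle$ and $\nu_j=0$ for $j>1$. The equations
\begin{equation}\label{eq:chain}
\pi_j=\pi_{j-1}+\lambda_j\mu_j+\nu_j\pmod 2\qquad(j\in[M])
\end{equation}
have a solution $\pi$ if and only if $\sum_j\lambda_j\mu_j=\nu_1$. The final list contains, for each $j\in[M]$ with $j\equiv e\pmod2$, the clause
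\[ (\pi_{j-1}\ne g)\ \vee\ (\mu_j\ne g')\ \vee\ (\pi_j=g+\lambda_jg'+\nu_j). \]
These are $M/2=h$ clauses on disjoint variables, and (c) is immediate.

The protocol exchanges $k$ bits. To make it a $k$-round clause game, give each bit its own round and let the other party's bit in that round be a dummy that is ignored. This does not change the value, since the dummy coins can be fixed in advance.

If $P\in\cP_0$, the prover sends $\alpha_i=U_i(\rho)$ and $\beta_i=V_i(\rho)$, which depend only on $\rho_1,\dots,\rho_{i-1}$. By Proposition~\ref{prop:decompose} the system~\eqref{eq:chain} is solvable, and any solution satisfies every clause. This proves (a).

Now let $P\in\cP_1$ and fix any strategy. Define $\Delta_0=1$ and
\[ \Delta_i=\Delta_{i-1}+(U_i(\rho)+\alpha_i)\,\rho_i+(V_i(\rho)+\beta_i)\,(\rho_i^2+1). \]
Given $\rho_1,\dots,\rho_{i-1}$, this is a polynomial of degree at most $2$ in $\rho_i$ whose constant and quadratic coefficients sum to $\Delta_{i-1}$. So if $\Delta_{i-1}\ne0$, then $\Delta_i=0$ with probability at most $2/|\F|$. It follows that $\Pr[\Delta_R\ne0]\ge\delta$.

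By Proposition~\ref{prop:decompose}, $\langle v,\Delta_R\rangle=\nu_1+\sum_j\lambda_j\mu_j$. With probability at least $\delta/2$ this equals $1$, and then the prover's $\pi$ violates~\eqref{eq:chain} for some $j$. With further probability $1/8$ we have $(e,g,g')=(j\bmod2,\pi_{j-1},\mu_j)$, and the prover loses. This proves (b).
\end{proof}

\subsection{Structural component}\label{sec:structural}

We measure a tree by a quantity that accounts for both its errors and its queries.

\begin{definition}[Discounted score~\cite{BB25}]
Fix $\theta=2^{-1/100}$. The {\sl discounted score} of a coloring $F$ is
\[ \ds(F)=\max_T\ \E_x\big[\Ind[T(x)=F(x)]\cdot\theta^{\cost_T(x)}\big], \]
where $T$ ranges over all decision trees.
\end{definition}

\begin{lemma}[Structural lemma]\label{lem:structural}
Let $\cG$ be a clause game with $k$ rounds and $h$ clauses, and let $N=6k+6h$ and $D=5k+2h$. The coloring $F_\cG:\zo^N\to\zo^{4k-2h}$ of Definition~\ref{def:coloring} below satisfies:
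\begin{enumerate}[label=(\alph*)]
\item If $\val(\cG)=1$, then $F_\cG$ is computed by a decision tree of depth $D$.
\item In all cases, $\ds(F_\cG)\le\theta^D\cdot\big(1-2^{-22}(1-\val(\cG))\big)$.
\end{enumerate}
\end{lemma}

\subsubsection{The construction}

Let $\gr:\zo^2\to\mathbb{Z}_4$ be the Gray code $00\mapsto0$, $01\mapsto1$, $11\mapsto2$, $10\mapsto3$. For pairs of bits $y,y',y''$, define
\[ G_2(y,y')=\Ind\big[\gr(y)+\gr(y')\in\{2,3\}\big],\qquad G_3(y,y',y'')=\Ind\big[\gr(y)+\gr(y')+\gr(y'')\in\{2,3\}\big]. \]
A tree evaluating one of these functions can leave one bit unread, and can choose which pair that bit lies in. It can never leave two bits unread.

\begin{proposition}\label{prop:gadget}
The functions $G_2$ and $G_3$ have the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item Once all pairs but one are fixed, the function is one of the two remaining bits or its negation.
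\item The function is not constant on any subcube with two or more free variables.
\item For each $w\in\zo^3$, there are two strings $z\in\zo^3$ at which flipping any single $z_i$ changes the value of $G_3(z_1w_1,z_2w_2,z_3w_3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The four sets of two consecutive residues are the images under $\gr$ of the four sets obtained by fixing one bit of a pair. This gives (G1). With two free bits, the sum takes at least three values in $\mathbb{Z}_4$, which gives (G2).

For (G3), $\gr(z_iw_i)$ ranges over $\{1,2\}$ or $\{3,0\}$ once $w_i$ is fixed. So it equals an odd constant plus $z_i'$, where $z_i'$ is $z_i$ or its negation. The sum is then an odd constant plus $z_1'+z_2'+z_3'$, and $G_3$ is the indicator of $z_1'=z_2'=z_3'$ or its negation. Take $z'=000$ and $z'=111$.
\end{proof}

\begin{definition}[The coloring $F_\cG$]\label{def:coloring}
The input $x$ consists of:
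\begin{itemize}
\item {\sl Message variables:} two pairs $y_j^0,y_j^1\in\zo^2$ for each round $j\in[k]$;
\item {\sl Coin variables:} two bits $\xi_j^0,\xi_j^1$ for each $j\in[k]$;
\item {\sl Clause variables:} two bits $\zeta_i^0,\zeta_i^1$ for each $i\in[3h]$.
\end{itemize}
From these we define
\[ c_j=G_2(y_j^0,y_j^1),\qquad p_j=c_1\oplus\cdots\oplus c_j,\qquad r_j=\xi_j^{p_j},\qquad z_i=\zeta_i^{p_k}, \]
and we let $w_j^a$ be the parity of the pair $y_j^a$. If the $t$-th clause of $\cG(r)$ has literals $\sigma_{j_1}=a_1$, $\sigma_{j_2}=a_2$ and $\sigma_{j_3}=a_3$, we set
\[ o_t=G_3\big(z_{3t-2}\,w_{j_1}^{a_1},\ z_{3t-1}\,w_{j_2}^{a_2},\ z_{3t}\,w_{j_3}^{a_3}\big). \]
Call the pair $y_j^a$ {\sl recorded} if the literal $\sigma_j=a$ does not occur in $\cG(r)$. The color $F_\cG(x)$ is the concatenation of $c$, $r$, $o$, and the parities of the $2k-3h$ recorded pairs in lexicographic order.
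\end{definition}

The {\sl active} variables at $x$ are the message variables, the $\xi_j^{p_j}$, and the $\zeta_i^{p_k}$. There are $5k+3h=D+h$ of them, and the other variables are {\sl inactive}.

Informally, a tree sends the message $\sigma_j=a$ by leaving a bit of $y_j^a$ unread. It has to do so before seeing $r_j$, because $c_j$ determines where $r_j$ is stored. Each satisfied clause later saves it one query.

\begin{proof}[Proof of Lemma~\ref{lem:structural}(a)]
Fix a strategy that always wins. For $j=1,\dots,k$, the tree computes $\sigma_j$ from $r_1,\dots,r_{j-1}$ and reads the pair $y_j^{1-\sigma_j}$. By (G1), it learns $c_j$ by reading one bit of $y_j^{\sigma_j}$. Call the other bit the {\sl hole} of round $j$. The tree now knows $p_j$, and reads $r_j=\xi_j^{p_j}$.

After round $k$, it chooses a true literal $\sigma_j=a$ in each clause of $\cG(r)$. For that literal, it sets aside the hole of round $j$, which lies in $y_j^a$, and the variable $z_i$ that is paired with $w_j^a$. It reads all active variables that have not been read or set aside. By (G1), each $o_t$ is now determined by just one of $z_i$ and $w_j^a$, and the tree reads $z_i$ or the hole accordingly.

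The tree now knows the color. It has read no inactive variable, and all active variables except one per clause, for a total of $D$ queries.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:structural}(b)}

Write $F=F_\cG$. Call a subcube {\sl tight} if it has codimension exactly $D$ and $F$ is constant on it. We show that a tree is penalized at every leaf that is not tight, and that a tree with mostly tight leaves yields a good prover.

A color $\kappa$ in the range of $F$ specifies $c$ and $r$, and hence the active variables and the clauses. Partition these active variables into {\sl groups}:
\begin{itemize}
\item For each clause, a {\sl clause group}, made up of the $12$ message variables of its three rounds and its three active clause variables;
\item For each round that occurs in no clause, its four message variables;
\item Each active coin variable by itself.
\end{itemize}
The event $F(x)=\kappa$ is a conjunction of one condition per group. The condition of a group involves only the variables of that group, and says that the values $c_j$, $r_j$, $o_t$ and recorded parities computed from them agree with $\kappa$. (Here the addresses $p_j$ and the clauses are those specified by $\kappa$.)

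\begin{proposition}[Subcubes]\label{prop:subcube}
Let $C$ be a subcube.
\begin{enumerate}[label=(\alph*)]
\item If $C$ is tight, then it fixes no inactive variable and leaves exactly one variable free in each clause group. Here activity and groups refer to the color of $C$.
\item If $C$ is not tight, then $\Pr_{x\in C}[F(x)=\kappa]\cdot\theta^{\codim(C)-D}\le1-2^{-15}$ for every color $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a color $\kappa$ in the range of $F$. Call a group {\sl overfull} if it is a clause group in which $C$ leaves at least two variables free, or another group in which $C$ leaves at least one variable free. We claim that the condition of an overfull group holds with probability at most $3/4$ on $C$.

If the group has a free coin variable, or a free variable in a recorded pair, then flipping that variable changes a value that the condition prescribes, so the probability is at most $1/2$. Otherwise it is a clause group. Pick two of its free variables and fix the others arbitrarily. If the two are message variables of the same round $j$, then $c_j$ is not constant on their four settings, by (G2). If not, they control two different input bits of $G_3$, and $o_t$ is not constant on their four settings, again by (G2). This proves the claim.

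Let $u$ be the number of overfull groups. The groups are disjoint and have at most $15$ variables each, and there are $D+h$ active variables. Therefore
\begin{equation}\label{eq:overfull}
\Pr_{x\in C}[F(x)=\kappa]\le(3/4)^u\qquad\text{and}\qquad\codim(C)\ge D-14u.
\end{equation}
If $C$ is tight with color $\kappa$, then $u=0$. So $C$ fixes at least $D$ active variables, with equality only if each clause group has a free variable. Since $\codim(C)=D$, part (a) follows.

For (b) there are three cases. If $\codim(C)>D$, the left side is at most $\theta$. If $\codim(C)<D$, then~\eqref{eq:overfull} and $3/4\le\theta^{28}$ bound the probability by $\theta^{2(D-\codim(C))}$, and the left side is again at most $\theta$. Note that $\theta\le1-2^{-15}$. Finally, if $\codim(C)=D$, then $F$ is not constant on $C$, so the condition of some group fails somewhere on $C$. It involves at most $15$ variables, and so fails with probability at least $2^{-15}$.
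\end{proof}

\begin{proposition}[From trees to provers]\label{prop:prover}
For every decision tree $T$, the probability $\tau$ that a uniform input reaches a leaf that is not tight satisfies $\tau\ge(1-\val(\cG))/68$.
\end{proposition}

\begin{proof}
Say that round $j$ is {\sl settled} at a node if all of $c_1,\dots,c_j$ are constant on that node. A query to $\xi_j^0$ or $\xi_j^1$ is {\sl premature} if round $j$ is not settled at the node making it. A query to a clause variable is premature if round $k$ is not settled there.

\medskip\noindent{\bf Premature queries are rare.} Consider a node that makes the first premature query on its path, and let $j$ be the round in question. On this node $c_1,\dots,c_j$ are independent. One of them is a nonconstant function of at most four bits, so $p_j$ takes each value with probability at least $1/16$. Thus the queried variable is inactive with probability at least $1/16$, in which case the leaf reached is not tight, by Proposition~\ref{prop:subcube}(a). These nodes are disjoint subcubes, so summing over them gives
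\begin{equation}\label{eq:premature}
\Pr[T\text{ makes a premature query}]\le16\tau.
\end{equation}

\medskip\noindent{\bf The prover.} Let $\omega$ consist of the message variables and the values of the inactive variables. The message variables determine which variables are active, so $x\mapsto(\omega,r,z)$ is a bijection, and $\omega$, $r$, $z$ are independent and uniform.

For each $j$, follow the path of $x$ in $T$ and stop at the first node that is a leaf, or has round $j$ settled, or makes a premature query. Set $\sigma_j=1$ if some bit of $y_j^1$ is free at this node, and $\sigma_j=0$ otherwise. Before this node the tree has queried no clause variable and no $\xi_i^a$ with $i\ge j$, since such a query would have been premature. Hence $\sigma_j$ is a function of $\omega$ and $r_1,\dots,r_{j-1}$.

For each fixed $\omega$ we have therefore defined a strategy for $\cG$, and it loses with probability at least $1-\val(\cG)$. When it loses, let $t$ be the index of the first violated clause. Both $t$ and the three parities that enter $o_t$ are determined by $(\omega,r)$. Let $B$ be the event that the strategy loses and that flipping any one of $z_{3t-2},z_{3t-1},z_{3t}$ changes $o_t$. By (G3) and the independence of $z$,
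\begin{equation}\label{eq:bad}
\Pr[B]\ge(1-\val(\cG))/4.
\end{equation}

\medskip\noindent{\bf A loss costs a query.} Suppose that $B$ occurs and that $T$ makes no premature query. We claim that the leaf reached is not tight.

Assume that it is. Then every round is settled at the leaf, so for each $j$, round $j$ is settled at the node used to define $\sigma_j$. By (G2), at most one message variable of round $j$ is free at that node. By the definition of $\sigma_j$, the pair $y_j^{1-\sigma_j}$ is thus fixed there, and so also at the leaf.

Now consider the group of clause $t$. Each of its literals $\sigma_j=a$ is false, so the corresponding pair $y_j^a=y_j^{1-\sigma_j}$ is fixed. Its other three pairs are recorded, and are fixed because the leaf is monochromatic. Its three clause variables are fixed, because flipping any of them changes the color. The group has no free variable, contradicting Proposition~\ref{prop:subcube}(a).

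\medskip
The claim and~\eqref{eq:premature} give $\Pr[B]\le16\tau+\tau$. The proposition now follows from~\eqref{eq:bad}.
\end{proof}

To finish the proof of Lemma~\ref{lem:structural}(b), let $T$ be any tree and condition on the leaf reached. A tight leaf contributes at most $\theta^D$, and by Proposition~\ref{prop:subcube}(b) any other leaf contributes at most $(1-2^{-15})\theta^D$. Hence
\[ \E_x\big[\Ind[T(x)=F(x)]\cdot\theta^{\cost_T(x)}\big]\le\theta^D(1-2^{-15}\tau)\le\theta^D\big(1-2^{-22}(1-\val(\cG))\big), \]
by Proposition~\ref{prop:prover}. \qed

\subsection{Amplification}\label{sec:amplify}

For colorings $F_1,\dots,F_m$ on disjoint sets of variables, let $F_1\times\cdots\times F_m$ be the coloring that outputs all $m$ colors.

\begin{proposition}[Tensorization~\cite{BB25}]\label{prop:tensor}
$\ds(F_1\times\cdots\times F_m)\le\prod_{i=1}^m\ds(F_i)$.
\end{proposition}

\begin{proof}
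We show by induction on the depth of $T$, for all colorings at once, that $T$ scores at most $\prod_i\ds(F_i)$. A single leaf labeled $(\kappa_1,\dots,\kappa_m)$ scores $\prod_i\Pr[F_i=\kappa_i]\le\prod_i\ds(F_i)$.

Otherwise, say the root queries a variable of $F_1$, and let $F_1^0,F_1^1$ be the two restrictions of $F_1$. By induction $T$ scores at most
\[ \tfrac\theta2\big(\ds(F_1^0)+\ds(F_1^1)\big)\prod_{i>1}\ds(F_i). \]
The first factor is at most $\ds(F_1)$, since it is the score of the tree for $F_1$ that queries this variable and then continues optimally.
\end{proof}

To obtain a boolean function, we use an encoding of the color to select the variables of a parity.

\begin{lemma}[From colorings to boolean functions]\label{lem:boolean}
Let $F:\zo^{N'}\to\Omega$ be a coloring, and let $\mathrm{Enc}:\Omega\to\zo^\ell$ be a code of minimum distance at least $N'$. For $u=(u_{i,a})_{i\in[\ell],\,a\in\zo}$, define
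\[ f(x,u)=\bigoplus_{i=1}^\ell u_{i,\,\mathrm{Enc}(F(x))_i}. \]
If $F$ has a tree of depth $D'$, then $f$ has a tree of depth $D'+\ell$. Moreover, every tree $T$ of size $S$ satisfies
\[ 1-2\,\dist(f,T)\le\ds(F)^{100/101}\cdot(S/2^\ell)^{1/101}. \]
\end{lemma}

\begin{proof}
For the first claim, compute $F(x)$ and then read the $\ell$ selected variables.

For the second, say that a leaf of $T$ {\sl covers} a color $\kappa$ if it fixes all $\ell$ variables $u_{i,\mathrm{Enc}(\kappa)_i}$. Let $\Cov$ be the event that the leaf reached by $(x,u)$ covers $F(x)$. Conditioned on $x$ and on a leaf that does not cover $F(x)$, the bit $f(x,u)$ is uniform. Hence $1-2\,\dist(f,T)\le\Pr[\Cov]$.

For each $u$, define a tree $T_u$ for $F$ that runs $T$ with $u$ hardwired. If the leaf reached covers exactly one color, $T_u$ outputs that color. If it covers two or more, $T_u$ reads the rest of $x$ and outputs $F(x)$. If it covers none, $T_u$ outputs an arbitrary color.

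A leaf that covers one color fixes at least $\ell$ variables of $u$, and a leaf that covers two fixes at least $\ell+N'$ of them. So on the event $\Cov$, we have $T_u(x)=F(x)$ and $\cost_{T_u}(x)\le\cost_T(x,u)-\ell$. Averaging over $u$,
\[ \E\big[\Ind[\Cov]\cdot\theta^{\cost_T-\ell}\big]\le\ds(F). \]
Since $\theta=2^{-1/100}$, H\"older's inequality gives
\[ \Pr[\Cov]=\E\Big[\big(\Ind[\Cov]\cdot\theta^{\cost_T-\ell}\big)^{\frac{100}{101}}\big(2^{\cost_T-\ell}\big)^{\frac1{101}}\Big]\le\ds(F)^{\frac{100}{101}}\cdot(S/2^\ell)^{\frac1{101}}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

Take $k$ and $h$ from Lemma~\ref{lem:game}, and $N$ and $D$ from Lemma~\ref{lem:structural}. Then $k\le9bR$, $N\le8k$, $D\le6k$ and $N\le2D$. Let $\ell=d-mD$, so that $\ell\ge32mk$.

Fix a code that encodes $m(4k-2h)\le\ell/8$ bits into $\ell$ bits with distance at least $\ell/4\ge mN$. It exists by the Gilbert--Varshamov bound, since $\frac18+H(\frac14)<1$ for the binary entropy function $H$.

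Given $P_1,\dots,P_m\in\cP$, let $F=F_{\cG_{P_1}}\times\cdots\times F_{\cG_{P_m}}$, and let $f$ be the function of Lemma~\ref{lem:boolean}. It has $mN+2\ell\le2d$ variables, and we add dummy variables to reach $n$. Dummy variables do not help a tree, since fixing them in the best way increases neither its size nor its error. In $\Dyes$ the $P_i$ are independent and uniform in $\cP_0$, and in $\Dno$ they are independent and uniform in $\cP_1$.

\medskip\noindent{\bf Part (a).} By Lemmas~\ref{lem:game}(a) and~\ref{lem:structural}(a), $F$ has a tree of depth $mD$. So $f$ has a tree of depth $mD+\ell=d$.

\medskip\noindent{\bf Part (b).} Lemmas~\ref{lem:game}(b) and~\ref{lem:structural}(b), together with Proposition~\ref{prop:tensor}, give
\[ \ds(F)\le\theta^{mD}(1-2^{-26}\delta)^m\le2^{-mD/100}\exp(-2^{-26}\delta m). \]
By Lemma~\ref{lem:boolean}, $1-2\,\dist(f,T)\le\exp(-2^{-27}\delta m)\cdot(S/2^{mD+\ell})^{1/101}$, as required.

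\medskip\noindent{\bf Part (c).} In Definition~\ref{def:coloring}, the string $r$ is computed from the input without reference to the game, and the color depends on the game only through $\cG(r)$. By Lemma~\ref{lem:game}(c), the value of $f$ at a given input is therefore a fixed function of one evaluation of each $P_i$, at a point determined by that input. So the values of $f$ on fewer than $2^R$ inputs are determined by $P_1|_{Z_1},\dots,P_m|_{Z_m}$, for fixed sets $Z_i$ of size less than $2^R$. Proposition~\ref{prop:hide} and the independence of the $P_i$ complete the proof. \qed

\subsection{Choosing the parameters}\label{sec:parameters}

Consider an adaptive algorithm that makes fewer than $2^R$ queries, and fix its random bits. Each possible transcript specifies the values of $f$ on fewer than $2^R$ inputs, so by Theorem~\ref{thm:hard}(c) it has the same probability under $\Dyes$ and $\Dno$. Hence any algorithm that distinguishes the two distributions makes at least $2^R$ queries.

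\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $d=\lfloor\log s\rfloor$ and $m=\lceil2^{28}\log K\rceil$, so that $d/m=\Theta(L)$. Let $R$ be the largest integer such that $400\,mbR\le d$ for $b=\lceil\log R\rceil+2$. Then $R=\Omega(L/\log L)$ and $\delta\ge1-R\,2^{1-b}\ge\frac12$.

Functions from $\Dyes$ have trees of size at most $2^d\le s$. If $f$ is from $\Dno$ and $T$ has size at most $Ks\le2K\cdot2^d$, then
\[ 1-2\,\dist(f,T)\le e^{-\log K}(2K)^{1/101}\le1/K. \]
So $\dist(f,T)>\frac12-\frac1K$, and the algorithm must distinguish $\Dyes$ from $\Dno$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:gap} with the constant $K=1/(\frac12-\eps)$. Then $L=\Theta(\log s)$, and $2^{\Omega(L/\log L)}=s^{\Omega(1/\log\log s)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $s=2^d$, $n=2d$, $m=1$, $b=\lceil\log A\rceil+3$ and $R=\lfloor d/(400b)\rfloor$. Since $1-t\ge4^{-t}$ for $0\le t\le\frac12$, we have $\delta\ge2^{-R/(2A)}$.

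By Theorem~\ref{thm:hard}(b), every function from $\Dno$ has distance at least $\frac12(1-\exp(-2^{-27}\delta))\ge2^{-29}\delta$ from every size-$s$ tree. So the tester with $\eps=2^{-30}\delta$ distinguishes $\Dyes$ from $\Dno$, and
\[ Q(s)\ge2^R(\eps/n)^A\ge2^{R/2}(2^{31}d)^{-A}\ge s^{1/(1000b)} \]
once $s$ is large enough in terms of $A$.
\end{proof}

\section{Proofs of Corollaries~\ref{cor:reconstruct} and~\ref{cor:depth}}

\begin{proof}[Proof of Corollary~\ref{cor:reconstruct}]
We use the standard reduction from testing to reconstruction. Compare $f$ with $T$ on a large constant number of uniform inputs, and accept if they disagree on at most a $0.17$ fraction of them. This takes $O(q+1)$ queries to $f$.

If $f$ is a size-$s$ tree, we accept with probability at least $2/3$. If $f$ is $(\frac12-\frac1K)$-far from every size-$Ks$ tree, then $\dist(f,T)>\frac14$ and we reject with probability at least $2/3$. Theorem~\ref{thm:gap} gives $q\ge2^{\Omega(L/\log L)}$. If $q\le\polylog(s)$, it follows that $L=O(\log\log s\cdot\log\log\log s)$, and we have $K=s^{1/L}$.
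\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:depth}]
In the proof of Theorem~\ref{thm:main} with $s=2^d$, the functions from $\Dyes$ have depth $d$. Those from $\Dno$ are $\eps$-far from all trees of size $2^d$, and so from all trees of depth $d$. This gives the first claim.

The acceptance probability of a $q$-query quantum algorithm is a polynomial of degree at most $2q$ in the truth table of $f$~\cite{BBC01}. If $2q<2^R$, then by Theorem~\ref{thm:hard}(c) each of its monomials has the same expectation under $\Dyes$ and $\Dno$. The arguments of Section~\ref{sec:parameters} therefore apply with $2^{R-1}$ in place of $2^R$.
\end{proof}

\end{document}
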